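\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Div}{div}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\DD}{\mathbb D}

\begin{document}
\title[Laplace eigenvalues on closed surfaces]{An isoperimetric inequality for Laplace eigenvalues on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $k$-th nonzero Laplace eigenvalue of a closed surface of unit area is at most $8\pi k+8\cA$, where $\cA$ is the area of the Hahn metric, a conformal invariant independent of $k$. The coefficient $8\pi$ is optimal in every conformal class. The invariant $\cA$ equals $0$ for the sphere and $\pi/2$ for the projective plane, so the inequality contains the sharp bounds of Karpukhin, Nadirashvili, Penskoi and Polterovich and of Karpukhin. We also obtain the bound $8\pi k+O(k^{1/3})$ uniformly over all metrics on a given surface. The main new ingredient is a lower bound on the spectral index of an arbitrary harmonic map from a surface to a sphere.
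\end{abstract}
\maketitle

\section{Introduction and main results}

Throughout, $M$ is a closed connected surface, orientable or not, and $b=2-\chi(M)$. For a Riemannian metric $g$ on $M$, denote by
$$
0=\lambda_0(M,g)<\lambda_1(M,g)\leqslant\lambda_2(M,g)\leqslant\dots
$$
the eigenvalues of the nonnegative Laplacian $\Delta$, listed with multiplicity, and put $\bar\lambda_k(M,g)=\lambda_k(M,g)\Area(M,g)$. The isoperimetric problem asks for the quantities
$$
\Lambda_k(M,\cC)=\sup_{g\in\cC}\bar\lambda_k(M,g),\qquad
\Lambda_k(M)=\sup_{\cC}\Lambda_k(M,\cC),
$$
where $\cC$ denotes a conformal class. Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} proved that $\Lambda_k(\mathbb S^2)=8\pi k$. The purpose of this paper is to extend their inequality, with the same coefficient of $k$, to all surfaces.

\begin{Definition}
Let $\DD\subset\mathbb C$ be the unit disc. The \emph{conformal radius} of $(M,g)$ at $x$ is
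$$
r(x)=\sup\{\|d\varphi(0)\|:\ \varphi\colon\DD\to M\text{ a conformal embedding},\ \varphi(0)=x\}\in(0,\infty].
$$
The \emph{Hahn area} of the class $\cC=[g]$ is
$$
\cA(M,\cC)=\int_M r^{-2}\,dv_g .
$$
\end{Definition}

The function $r$ is lower semicontinuous and bounded away from zero, so $\cA$ is finite. The tensor $r^{-2}g$ depends only on $\cC$. It is known in function theory as the Hahn metric, see \cite{Minda}.

\begin{Theorem}\label{main}
For every closed surface $M$, every conformal class $\cC$ and every $k\geqslant1$,
\begin{equation}\label{main:ineq}
\Lambda_k(M,\cC)\leqslant 8\pi k+8\cA(M,\cC).
\end{equation}
\end{Theorem}

Colbois and El Soufi \cite{CE} showed that the sequence $\Lambda_k(M,\cC)-8\pi k$ is nonnegative and nondecreasing. By Theorem~\ref{main} it converges. Thus in every conformal class
$$
\Lambda_k(M,\cC)=8\pi k+\mathrm{const}+o(1),\qquad k\to\infty .
$$
Any choice of embedded discs makes \eqref{main:ineq} explicit.

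\begin{Corollary}\label{explicit}
Let $g_0\in\cC$ have constant curvature $1$, $0$ or $-1$. In the last two cases let $s$ be the length of its shortest closed geodesic. Then for all $k\geqslant1$
$$
\Lambda_k(M,\cC)-8\pi k\leqslant
\begin{cases}
0,& M=\mathbb S^2,\\
4\pi,& M=\mathbb{RP}^2,\\
32\Area(M,g_0)/s^2,&\chi(M)=0,\\
4\pi|\chi(M)|\coth^2(s/4),&\chi(M)<0.
\end{cases}
$$
\end{Corollary}

The first two lines are the sharp inequalities of \cite{KNPP} and \cite{Kar}. In particular, neither of the constants $8\pi$ and $8$ in \eqref{main:ineq} can be lowered.

The Hahn area is unbounded on the moduli space. The next result does not involve the conformal class.

\begin{Theorem}\label{uniform}
There is a universal constant $C$ such that, for every closed surface $M$ and every $k\geqslant1$,
$$
8\pi k\leqslant\Lambda_k(M)\leqslant 8\pi k+C\bigl(b+b^{2/3}k^{1/3}\bigr).
$$
In particular, $\Lambda_k(M)/k\to8\pi$ as $k\to\infty$.
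\end{Theorem}

Both theorems rest on an estimate for harmonic maps. For a bounded real function $V$ on $M$, let $N(V)$ be the number of negative eigenvalues of $\Delta-V$, that is, the index of the form
$$
Q_V(f)=\int_M\bigl(|df|^2-Vf^2\bigr)\,dv_g .
$$
The \emph{spectral index} of a harmonic map $\Phi\colon M\to\mathbb S^n$ is $\Ind(\Phi)=N(|d\Phi|^2)$.

\begin{Theorem}\label{index}
Every smooth harmonic map $\Phi\colon(M,g)\to\mathbb S^n$ satisfies
$$
\Ind(\Phi)\geqslant\frac1{8\pi}\int_M\Bigl(|d\Phi|^2-\frac8{r^2}\Bigr)_+dv_g .
$$
\end{Theorem}

\begin{Remark}
The index bounds used in \cite{KNPP,Kar} depend on the fact that harmonic spheres are isotropic \cite{Calabi}, and on the algebraic geometry that comes with it, notably the work of Ejiri \cite{Ejiri}. Isotropy fails in higher genus. We observe that every harmonic map becomes isotropic when it is regarded as a section of a flat bundle of infinite rank. Theorem~\ref{index} then follows from a local computation with the Green function of a disc.
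\end{Remark}

\subsection*{Organization of the paper}
Section~\ref{overview} reviews earlier work and states the existence theorem that we use. It also formulates the conjecturally optimal form of Theorem~\ref{uniform}, which we do not prove. The flat bundle is constructed in Section~\ref{flat}, and Theorem~\ref{index} is proved in Section~\ref{sec:index}. Theorems~\ref{main} and~\ref{uniform} are deduced in Sections~\ref{sec:main} and~\ref{sec:uniform}. Appendix~\ref{app} contains a proof of a known lemma on sign-changing potentials.

\section{Upper bounds and maximal metrics for eigenvalues on surfaces}\label{overview}

The first results concerned $k=1$. Hersch \cite{Hersch} found $\Lambda_1(\mathbb S^2)=8\pi$, Li and Yau \cite{LY} found $\Lambda_1(\mathbb{RP}^2)=12\pi$, and Nadirashvili \cite{Nad} found $\Lambda_1(\mathbb T^2)=8\pi^2/\sqrt3$. For orientable surfaces of genus $\gamma$, Yang and Yau \cite{YY} proved that $\Lambda_1(M)\leqslant8\pi(\gamma+1)$.

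For higher eigenvalues, Korevaar \cite{Kor} obtained a bound linear in $k$, and Hassannezhad \cite{Has} improved it to $C(k+\gamma)$. Combining the inequality on the sphere with branched coverings gives
$$
\Lambda_k(M)\leqslant8\pi k\left[\frac{\gamma+3}2\right]
$$
for orientable $M$, see \cite{KNPP2}. Recently Caniato \cite[Theorem 1.4]{Can} proved an inequality for Schr\"odinger operators on orientable surfaces. With the choice $N=2k$ of his parameter it yields
$$
\Lambda_k(M)\leqslant8\pi(2k+\gamma-1).
$$
For $\gamma\geqslant1$ the coefficient of $k$ in both bounds is at least $16\pi$. To our knowledge, the optimal coefficient $8\pi$ was previously established only for $\mathbb S^2$ and $\mathbb{RP}^2$.

On the torus, Kao, Lai and Osting \cite{KLO} conjectured that $\Lambda_k(\mathbb T^2)=8\pi^2/\sqrt3+8\pi(k-1)$. The case $k=2$ is the subject of a recent preprint of Pigazzini \cite{Pig}. Theorem~\ref{uniform} confirms the leading term of this conjecture. In the equilateral class, Corollary~\ref{explicit} and \cite{CE,Nad} give, for all $k$,
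$$
20.4<\frac{8\pi^2}{\sqrt3}-8\pi\leqslant\Lambda_k(\mathbb T^2,\cC_{\rm eq})-8\pi k\leqslant16\sqrt3<27.8 .
$$

The term $b$ in Theorem~\ref{uniform} cannot be removed. Indeed, gluing projective planes or equilateral tori to round spheres, as in \cite{CE}, shows that $\Lambda_k(M)\geqslant8\pi k+4\pi b$ if $M$ is non-orientable and $k\geqslant b$, and that $\Lambda_k(M)\geqslant8\pi k+(8\pi^2/\sqrt3-8\pi)\gamma$ if $M$ is orientable and $k\geqslant\gamma$. This suggests the following statement.

\begin{Conjecture}\label{conj}
For every closed surface and every $k\geqslant1$, one has $\Lambda_k(M)\leqslant8\pi k+4\pi b$.
\end{Conjecture}

Our results fall short of this. Corollary~\ref{explicit} gives a remainder $O(b)$ when the hyperbolic systole $s$ is bounded below, and a remainder $4\pi(b-2)(1+o(1))$ as $s\to\infty$. For conformal classes containing long cylinders, the only uniform remainder we obtain is that of Theorem~\ref{uniform}.

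We shall use the following theorem of Nadirashvili--Sire and Petrides \cite{NS,Pet1,Pet2}, in the form given in \cite[Theorem 1.1]{KNPP2}. The harmonic map is produced in the proof of that theorem; see also \cite[Corollary 4.7]{Kok}. We set $\Lambda_0(M,\cC)=0$.

\begin{Theorem}\label{existence}
Let $k\geqslant1$ and $g\in\cC$. If $\Lambda_k(M,\cC)>\Lambda_{k-1}(M,\cC)+8\pi$, then there is a smooth nonconstant harmonic map $\Phi\colon(M,g)\to\mathbb S^n$ such that the metric $|d\Phi|^2g$, which may have conical singularities, has $k$-th eigenvalue $1$ and area $\Lambda_k(M,\cC)$.
\end{Theorem}

The index of $Q_{|d\Phi|^2}$ is the number of eigenvalues of this metric that are less than $1$. Hence the map in Theorem~\ref{existence} satisfies
\begin{equation}\label{maximal}
\Ind(\Phi)\leqslant k,\qquad\int_M|d\Phi|^2\,dv_g=\Lambda_k(M,\cC).
\end{equation}

\section{Harmonic maps and flat bundles}\label{flat}

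Let $\Phi\colon M\to\mathbb S^n\subset\mathbb R^{n+1}$ be harmonic, and write $Q=Q_{|d\Phi|^2}$. In a conformal coordinate $z=x+iy$ the harmonic map equation reads $\Phi_{z\bar z}=-|\Phi_z|^2\Phi$. Whenever we work in such a coordinate, norms of $1$-forms are taken in the metric $|dz|^2$, so that $|d\Phi|^2=4|\Phi_z|^2$.

We first recall the associated family of flat connections, due to Pohlmeyer \cite{Pohl} and Uhlenbeck \cite{Uhl}. Put
$$
A=d\Phi\,\Phi^T-\Phi\,d\Phi^T=a\,dz+\bar a\,d\bar z,\qquad\nabla=d-A .
$$
The form $A$ takes values in skew-symmetric matrices, satisfies $A\Phi=d\Phi$, and maps $\Phi^\perp$ to $\mathbb R\Phi$. Consequently $\nabla\Phi=0$, and $\nabla$ preserves the splitting $\mathbb R\Phi\oplus\Phi^\perp$. For $\tau\in\mathbb C$ with $|\tau|=1$, define a real orthogonal connection by
\begin{equation}\label{D}
D_z=\nabla_z+\tau a,\qquad D_{\bar z}=\nabla_{\bar z}+\tau^{-1}\bar a .
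\end{equation}
It is flat. Indeed, with $B=\Phi_z\Phi_{\bar z}^T-\Phi_{\bar z}\Phi_z^T$ one has $a_{\bar z}=B$, $\bar a_z=-B$ and $[a,\bar a]=-B$, and therefore
$$
[D_z,D_{\bar z}]=-\bigl((\tau^{-1}-1)+(\tau-1)+(\tau-1)(\tau^{-1}-1)\bigr)B=0 .
$$

We now consider all values of $\tau$ at once. Give the unit circle its invariant probability measure. For $p\in M$, let $\cH_p$ be the real Hilbert space of functions $X=\sum_jX_j\tau^j$ in $L^2(\mathbb S^1,\mathbb R^{n+1})$ such that
$$
X_j\in\mathbb C\Phi(p)\ \text{ for even }j,\qquad X_j\perp\Phi(p)\ \text{ for odd }j .
$$
Formula \eqref{D} defines a flat orthogonal connection $D$ on the Hilbert bundle $\cH$. We regard $\Phi$ as a section of $\cH$ that does not depend on $\tau$. Then $|D\Phi|=|d\Phi|$.

Reversing the local orientation interchanges $a\,dz$ and $\bar a\,d\bar z$. This is compensated by the isometry $X(\tau)\mapsto X(\tau^{-1})$, which fixes $\Phi$. Using this isometry as the transition function between oppositely oriented charts, we obtain $\cH$, $D$ and $\Phi$ on non-orientable surfaces as well.

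Denote by $(\cdot,\cdot)$ the complex bilinear extension of the inner product of $\cH$, and by $|\cdot|$ the Hermitian norm. In an oriented chart there is an orthogonal splitting
$$
\cH\otimes\mathbb C=\cH^+\oplus\mathbb C\Phi\oplus\cH^-
$$
into the modes $j>0$, $j=0$ and $j<0$. Let $P^\pm$ be the projections onto $\cH^\pm$. The subbundles $\cH^\pm$ are complex conjugate to each other, and $(\cdot,\cdot)$ vanishes on $\cH^+\times(\cH^+\oplus\mathbb C\Phi)$. By \eqref{D}, the operator $D_z$ raises the Fourier degree by $0$ or $1$, and $D_{\bar z}$ lowers it by $0$ or $1$. Set $\sigma=D_z\Phi=\tau\Phi_z$. Since $\bar a\Phi_z=-|\Phi_z|^2\Phi$ and $\nabla_{\bar z}\Phi_z=0$, we have
\begin{equation}\label{sigma}
\sigma\in\cH^+,\qquad D_z\sigma\in\cH^+,\qquad D_{\bar z}\sigma=-|\sigma|^2\Phi,\qquad4|\sigma|^2=|d\Phi|^2 .
\end{equation}
Thus $\cH^+$ plays the part of Calabi's isotropic osculating space \cite{Calabi}.

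Let $M^*=\{d\Phi\neq0\}$. Define an $\cH$-valued $1$-form $\nu$ by $\nu=D\Phi/|D\Phi|$ on $M^*$ and $\nu=0$ elsewhere. The next proposition is in the spirit of the complex form of the second variation used by Micallef and Moore \cite{MM}.

\begin{Proposition}\label{key}
Let $X$ be a smooth real section of $\cH$, and let $f=(X,\Phi)$. Then
\begin{equation}\label{key:ineq}
Q(f)\leqslant\int_M\bigl(|DX|^2-2\langle DX,\nu\rangle^2\bigr)\,dv_g .
\end{equation}
\end{Proposition}

\begin{proof}
Both sides double on passing to the orientation cover, so we may assume that $M$ is oriented. Write $X=f\Phi+Y+\bar Y$ with $Y\in\cH^+$, and let $U=f\Phi+Y$. The behaviour of the Fourier degree under $D_z$ and $D_{\bar z}$ gives the orthogonal decompositions
$$
D_zU=f_z\Phi+P^+D_zX,\qquad D_{\bar z}U=f\bar\sigma+(1-P^-)D_{\bar z}X .
$$
Since $D$ is flat, $(|D_zU|^2-|D_{\bar z}U|^2)\,dz\wedge d\bar z=d(U,D\bar U)$, and the integral of this form vanishes. Hence
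$$
\int\bigl(|f_z|^2+|P^+D_zX|^2\bigr)\,dx\,dy=\int\bigl(f^2|\sigma|^2+|D_{\bar z}X|^2-|P^-D_{\bar z}X|^2\bigr)\,dx\,dy .
$$
As $X$ is real, $|P^-D_{\bar z}X|=|P^+D_zX|$ and $|DX|^2=4|D_{\bar z}X|^2$. Therefore
$$
Q(f)=\int\bigl(|DX|^2-8|P^+D_zX|^2\bigr)\,dx\,dy .
$$
Finally, on $M^*$ we have $\langle DX,\nu\rangle=2\Real(D_zX,\bar\sigma)/|\sigma|$. This is at most $2|P^+D_zX|$ in absolute value, because $\sigma\in\cH^+$.
\end{proof}

\section{A lower bound on the spectral index}\label{sec:index}

In this section we prove Theorem~\ref{index}. We may assume that $\Phi$ is nonconstant. The idea is to bound the number of positive eigenvalues of a contraction from below by its trace. Counting arguments of this type appear, for other operators, in \cite{Kroger} and \cite{Can}.

Let $\mathcal L$ be the Hilbert space of square integrable real $\cH$-valued $1$-forms on $M$. Let $E\subset\mathcal L$ be the closure of the set of forms $DX$ with $X$ smooth, and let $\Pi$ be the orthogonal projection onto $E$. The map
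$$
T\colon L^2(M^*)\to\mathcal L,\qquad Tu=u\nu,
$$
is isometric, and $T^*\xi=\langle\xi,\nu\rangle$. The operator $K=T^*\Pi T$ is self-adjoint and satisfies $0\leqslant K\leqslant1$.

\begin{Lemma}\label{rank}
There are orthonormal functions $u_1,\dots,u_m\in L^2(M^*)$, with $m\leqslant\Ind(\Phi)$, such that
\begin{equation}\label{rank:ineq}
2\|\Pi Tu\|^2-\|u\|^2\leqslant\sum_{j=1}^m\langle u,u_j\rangle^2\qquad\text{for all }u\in L^2(M^*).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\mathcal U$ be the spectral subspace of $K$ corresponding to the interval $(\frac12,1]$. The right-hand side of \eqref{key:ineq} equals $q(DX)$, where $q(\xi)=\|\xi\|^2-2\|T^*\xi\|^2$ is a bounded quadratic form on $E$. For $0\neq u\in\mathcal U$,
$$
q(\Pi Tu)=\langle Ku,u\rangle-2\|Ku\|^2=\langle K(1-2K)u,u\rangle<0 .
$$
So if $\mathcal U$ contains a subspace of finite dimension $l$, then $q$ is negative definite on an $l$-dimensional subspace of $E$. By density, there is an $l$-dimensional space of smooth sections $X$ on which $q(DX)$ is negative definite. By Proposition~\ref{key}, the map $X\mapsto(X,\Phi)$ is injective on this space and $Q$ is negative definite on its image. Hence $\dim\mathcal U\leqslant\Ind(\Phi)$.

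Let $u_1,\dots,u_m$ be an orthonormal basis of $\mathcal U$. The left-hand side of \eqref{rank:ineq} is $\langle(2K-1)u,u\rangle$. It remains to note that $2K-1\leqslant1$ on $\mathcal U$ and $2K-1\leqslant0$ on $\mathcal U^\perp$.
\end{proof}

We now apply \eqref{rank:ineq} to approximate delta functions.

\begin{Lemma}\label{density}
Let $p\in M^*$ be a Lebesgue point of $u_1,\dots,u_m$. Then
$$
\sum_{j=1}^mu_j(p)^2\geqslant\frac{|d\Phi|_g^2(p)}{8\pi}-\frac1{\pi r(p)^2}.
$$
\end{Lemma}

\begin{proof}
Let $\varphi\colon\DD\to M$ be a conformal embedding with $\varphi(0)=p$. We use it as a chart, in which $g=\rho^2|dz|^2$. Since $\DD$ is simply connected, parallel transport identifies $\cH|_{\DD}$ with $\DD\times\cH_p$ and $D$ with $d$.

Let $\eta_\varepsilon=\varepsilon^{-2}\eta(\cdot/\varepsilon)$, where $\eta\in C_c^\infty(\DD)$ is nonnegative with integral $1$. For small $\varepsilon$, take $u=\eta_\varepsilon/\rho$. Then
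\begin{equation}\label{rhs}
\langle u,u_j\rangle\to\rho(0)u_j(p)\qquad\text{as }\varepsilon\to0,
\end{equation}
and
$$
\xi:=Tu=\Real(\zeta\,dz),\qquad\zeta=\eta_\varepsilon\hat\sigma,\qquad\hat\sigma=\sigma/|\sigma| .
$$
Moreover $\|u\|^2=\int|\zeta|^2$ and $\Div\xi=\zeta_{\bar z}+\overline{\zeta_{\bar z}}$. Here and in the rest of the proof, integrals are taken over $\DD$ with respect to Lebesgue measure.

\smallskip
\emph{Step 1: comparison with the Dirichlet problem.} Let $X\in H^1_0(\DD,\cH_p)$ solve $X_{xx}+X_{yy}=\Div\xi$. The Dirichlet integral is conformally invariant, so $dX$, extended by zero, belongs to $E$. Since $\langle\xi,dX\rangle=\|dX\|^2$, we obtain
$$
\|\Pi\xi\|^2\geqslant\|dX\|^2=\iint G(z,w)\,\bigl(\Div\xi(z),\Div\xi(w)\bigr),
$$
where $G(z,w)=\frac1{2\pi}\log\bigl|\frac{1-z\bar w}{z-w}\bigr|$. Integration by parts turns the last integral into
$$
2\Real\iint G_{\bar z\bar w}\,\bigl(\zeta(z),\zeta(w)\bigr)+2\iint G_{\bar zw}\,\bigl(\zeta(z),\overline{\zeta(w)}\bigr).
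$$
The distributional derivatives are given by the Schiffer and Bergman kernels of the disc:
$$
G_{\bar z\bar w}=-\frac1{4\pi}\,\mathrm{p.v.}\frac1{(\bar z-\bar w)^2},\qquad
G_{\bar zw}=\frac14\delta(z-w)-\frac1{4\pi(1-\bar zw)^2}.
$$
The delta function contributes $\frac12\|u\|^2$ to $\|dX\|^2$. Therefore
\begin{equation}\label{kernel}
2\|\Pi Tu\|^2-\|u\|^2\geqslant\iint\kappa(z,w)\,\eta_\varepsilon(z)\eta_\varepsilon(w),
\end{equation}
where the integral is a principal value and
$$
\kappa(z,w)=-\frac1\pi\Real\left[\frac{(\hat\sigma(z),\hat\sigma(w))}{(\bar z-\bar w)^2}+\frac{(\hat\sigma(z),\overline{\hat\sigma(w)})}{(1-\bar zw)^2}\right].
$$

\smallskip
\emph{Step 2: the kernel near the diagonal.} By \eqref{sigma},
$$
(\sigma,\sigma)=(\sigma_z,\sigma_z)=(\sigma_z,\sigma_{\bar z})=0,\qquad(\sigma_{\bar z},\sigma_{\bar z})=|\sigma|^4 .
$$
Taylor's formula then gives
\begin{align*}
(\sigma(z),\sigma(w))&=-\tfrac12\bigl(\sigma(z)-\sigma(w),\sigma(z)-\sigma(w)\bigr)\\
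&=-\tfrac12|\sigma(w)|^4(\bar z-\bar w)^2+O(|z-w|^3).
\end{align*}
It follows that $\kappa$ is bounded near $(0,0)$, and that as $z,w\to0$
$$
\kappa(z,w)\to\frac{|\sigma(0)|^2}{2\pi}-\frac1\pi=\frac{\rho(0)^2|d\Phi|_g^2(p)}{8\pi}-\frac1\pi .
$$
Combining this with \eqref{rank:ineq}, \eqref{rhs} and \eqref{kernel}, and letting $\varepsilon\to0$, we find
$$
\sum_ju_j(p)^2\geqslant\frac{|d\Phi|_g^2(p)}{8\pi}-\frac1{\pi\rho(0)^2}.
$$
The supremum of $\rho(0)$ over all $\varphi$ is $r(p)$, which proves the lemma.
\end{proof}

The sum $\sum_ju_j^2$ is nonnegative and has integral $m\leqslant\Ind(\Phi)$. Integrating the positive part of the inequality of Lemma~\ref{density} over $M^*$ proves Theorem~\ref{index}. \qed

\begin{Remark}
Equality holds in Theorem~\ref{index} for the identity map of $\mathbb S^2$ and for the Veronese map $\mathbb{RP}^2\to\mathbb S^4$. Both have index $1$. In the round metrics, $|d\Phi|^2=2$ and $r=\infty$ for the first map, while $|d\Phi|^2=6$ and $r\geqslant2$ for the second (see the proof of Corollary~\ref{explicit}).
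\end{Remark}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

We argue by induction on $k$, following the scheme of \cite{KNPP}. Inequality \eqref{main:ineq} is trivial for $k=0$. Suppose that it holds for $k-1$. If $\Lambda_k(M,\cC)\leqslant\Lambda_{k-1}(M,\cC)+8\pi$, then it holds for $k$. Otherwise Theorem~\ref{existence} provides a harmonic map $\Phi$ satisfying \eqref{maximal}, and Theorem~\ref{index} gives
$$
8\pi k\geqslant8\pi\Ind(\Phi)\geqslant\int_M\bigl(|d\Phi|^2-8r^{-2}\bigr)\,dv_g=\Lambda_k(M,\cC)-8\cA(M,\cC).
$$
This completes the induction. \qed

\begin{proof}[Proof of Corollary~\ref{explicit}]
The plane embeds conformally in $\mathbb S^2$, so $r=\infty$ there. An open hemisphere centred at any given point embeds in $\mathbb{RP}^2$. Stereographic projection then gives $r\geqslant2$, whence $\cA\leqslant2\pi/4$. In the remaining cases every geodesic disc of radius $s/2$ is embedded. Such a disc has conformal radius $s/2$ in the flat case and $2\tanh(s/4)$ in the hyperbolic case, where the total area is $2\pi|\chi(M)|$.
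\end{proof}

We shall need a version of Theorem~\ref{main} for potentials of variable sign.

\begin{Corollary}\label{schr}
Let $(M,g)$ be a closed surface, possibly disconnected. For every real $W\in L^\infty(M)$,
$$
\int_MW\,dv_g\leqslant8\pi N(W)+8\cA(M,[g]).
$$
\end{Corollary}

\begin{proof}
All three terms are additive over components, so let $M$ be connected. We may assume that $\int W>0$ and, by Lemma~\ref{GNS}, that $W\geqslant0$. Then $Q_W(1)<0$, so $k=N(W)\geqslant1$.

There is a closed subspace $F\subset H^1(M)$ of codimension $k$ on which $Q_W\geqslant0$. It contains no nonzero constants, so $\|df\|^2\geqslant c\|f\|_{H^1}^2$ on $F$ for some $c>0$. For $0<\delta<1$ it follows that $Q_{(1-\delta)W}(f)\geqslant\delta c\|f\|^2_{H^1}$ on $F$. Since $H^1\subset L^4$, we get $Q_V\geqslant0$ on $F$ for every smooth $V>0$ sufficiently close to $(1-\delta)W$ in $L^2$. Thus $\lambda_k(M,Vg)\geqslant1$, and so $\int V\,dv_g\leqslant\Lambda_k(M,[g])$. Apply Theorem~\ref{main}, let $V\to(1-\delta)W$, and then let $\delta\to0$.
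\end{proof}

\section{Proof of Theorem~\ref{uniform}}\label{sec:uniform}

The lower bound is due to \cite{CE}. For $b\leqslant1$ the upper bound is contained in Corollary~\ref{explicit}, so we assume that $\chi(M)\leqslant0$. We shall cut $M$ across its long cylinders and apply Corollary~\ref{schr} to the resulting surface. The letters $C$ and $c$ denote positive universal constants.

A \emph{cylinder of length $T$} in $M$ is a conformally embedded copy $Z$ of $(0,T)\times\mathbb R/2\pi\mathbb Z$. We write $Z[t]$ for its part $[t,T-t]\times\mathbb R/2\pi\mathbb Z$. For an open set $\Omega\subset M$, let $r_\Omega$ be the conformal radius computed using only discs contained in $\Omega$.

\begin{Lemma}\label{thick}
For any metric $g$ on $M$ there are at most $Cb$ disjoint cylinders $Z_i$, of lengths $T_i\geqslant5$, such that
$$
\int_{M\setminus\bigcup Z_i[1]}r_\Omega^{-2}\,dv_g\leqslant Cb,\qquad\text{where }\ \Omega=M\setminus\bigcup Z_i[2].
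$$
\end{Lemma}

\begin{proof}
The statement is conformally invariant, so we may take $g$ of constant curvature.

Suppose that $g$ is hyperbolic. We use the collar theorem \cite[Chapter 4]{Buser}, applied to the orientation cover if necessary. For a small universal $\ell_0$, there are at most $3|\chi(M)|$ simple closed geodesics shorter than $\ell_0$. Their standard collars are disjoint, and the injectivity radius is at least $c$ outside these collars. Let the $Z_i$ be these collars, with the core geodesic removed when it is one-sided. Their lengths are at least $5$ if $\ell_0$ is small enough.

On the part of $Z_i$ within flat distance $2$ of the boundary of the collar, the hyperbolic and flat metrics are uniformly comparable. Hence $r_\Omega\geqslant c$ outside the collars and within flat distance $1$ of their boundaries. This region contributes at most $C\Area(M,g)\leqslant Cb$ to the integral. What remains is the flat $1$-neighbourhood of each one-sided core. It has flat area $2\pi$, and the open flat unit discs centred in it are embedded in $\Omega$. So it contributes at most $2\pi$.

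Suppose that $g$ is flat. After rescaling, $M$ has systole at least $\pi$ and becomes a cylinder of circumference $2\pi$ when cut along one or two closed geodesics. For a torus, cut along a shortest geodesic. For the Klein bottle generated by $(x,y)\mapsto(x+\alpha,-y)$ and $(x,y)\mapsto(x,y+\beta)$, cut along $x=0$ if $2\alpha\geqslant\beta$, and along $y=0$ and $y=\beta/2$ otherwise. Take this cylinder as $Z_1$ if its length is at least $5$, and take no cylinder otherwise. The domain of integration has area at most $10\pi$, and $r_\Omega\geqslant1$ on it.
\end{proof}

Fix a metric $g$, normalized so that $\lambda_k(M,g)=1$, and put $\mu=\Area(M,g)=\bar\lambda_k(M,g)$. Then $N(1)\leqslant k$. Let $L\geqslant8$ be a parameter, and call $Z_i$ \emph{long} if $T_i>L$.

\smallskip
\emph{Step 1: a cutoff function.} Let $Z_i$ be long, and let $\mu_i$ be its $g$-area. Divide $Z_i[2]$ into $n_i=1+[\sqrt{\mu_iT_i}\,]$ subcylinders of equal length. This length is at least $T_i/(2n_i)$, and one of the subcylinders has $g$-area at most $\mu_i/n_i$. On that subcylinder let $\vartheta$ be the function of the axial coordinate that equals $\pi/2$ on the middle third, vanishes at both ends, and is linear in between. Do this for every long cylinder, and set $\vartheta=0$ on the rest of $M$. By conformal invariance of the Dirichlet integral and the Cauchy--Schwarz inequality,
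\begin{equation}\label{cost}
\int_M\bigl(|d\vartheta|^2+\sin^2\vartheta\bigr)\,dv_g\leqslant\sum_{Z_i\text{ long}}\Bigl(\frac{Cn_i}{T_i}+\frac{\mu_i}{n_i}\Bigr)\leqslant C\Bigl(b+\sqrt{b\mu/L}\Bigr).
\end{equation}

\smallskip
\emph{Step 2: the cut surface.} Cut $M$ along the central circle of each chosen subcylinder. Attach a half-infinite flat cylinder to each resulting boundary circle, and add a point at its infinite end. This produces a closed, possibly disconnected surface $M'\supset\Omega$ with a conformal class $\cC'$. We claim that
\begin{equation}\label{cutarea}
\cA(M',\cC')\leqslant CbL .
\end{equation}
The set $M\setminus\bigcup Z_i[1]$ contributes at most $Cb$, by Lemma~\ref{thick}. If $Z_i$ is not long, then flat unit discs show that $Z_i[1]$ contributes at most $2\pi L$. If $Z_i$ is long, each of its two halves, together with the attached cap, is a conformal disc $\{|z|<1\}$. The part of this disc not yet counted is $\{|z|\leqslant e^{-1}\}$. There the conformal radius in the metric $|dz|^2$ is at least $1-e^{-1}$, so this part contributes at most $C$. This proves \eqref{cutarea}.

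\smallskip
\emph{Step 3: comparison of the indices.} The density $(\cos^2\vartheta-|d\vartheta|^2)\,dv_g$ vanishes near the cuts. Extended by zero to the caps, it has the form $W\,dv_{g'}$, where $g'\in\cC'$ is smooth and $W$ is bounded. If $f$ is a smooth function on $M'$, then $f\cos\vartheta$ is a Lipschitz function on $M$, and
$$
|d(f\cos\vartheta)|^2\leqslant\bigl(\cos\vartheta\,|df|+\sin\vartheta\,|f||d\vartheta|\bigr)^2\leqslant|df|^2+f^2|d\vartheta|^2 .
$$
Hence $Q_1(f\cos\vartheta)\leqslant Q_W(f)$, where the first form is taken on $M$ and the second on $M'$. It follows that $N(W)\leqslant N(1)\leqslant k$.

Corollary~\ref{schr}, together with \eqref{cost} and \eqref{cutarea}, now gives
$$
\mu\leqslant8\pi k+C\Bigl(bL+\sqrt{b\mu/L}\Bigr).
$$
Choosing $L=8+(\mu/b)^{1/3}$, we obtain $\mu\leqslant8\pi k+C(b+b^{2/3}\mu^{1/3})$. Young's inequality shows first that $\mu\leqslant C(k+b)$. Substituting this into the right-hand side proves Theorem~\ref{uniform}. \qed

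\appendix
\section{Reduction to nonnegative potentials}\label{app}

The following lemma and the variational idea of its proof are due to Grigor'yan, Nadirashvili and Sire \cite{GNS}; see also \cite[Section 2]{KNPP2}. We include an argument for the form in which we use it.

\begin{Lemma}\label{GNS}
For every real $W\in L^\infty(M)$ there is a bounded $V\geqslant0$ such that $N(V)\leqslant N(W)$ and $\int V\geqslant\int W$.
\end{Lemma}

\begin{proof}
Put $k=N(W)$ and $R=\|W\|_\infty$; we may assume that $R>0$. Negative definiteness of $Q_U$ on a fixed finite-dimensional space of smooth functions is a weak-$*$ open condition on $U$. Hence the set $\{U:|U|\leqslant R,\ N(U)\leqslant k\}$ is weak-$*$ compact. Let $V$ maximize the integral on this set. We show that $V\geqslant0$.

Let $\mathcal K=\ker(\Delta-V)$. Its elements lie in $W^{2,p}$ for all $p<\infty$. Suppose that $|U|\leqslant R$ and that the form $q_U(u)=\int(U-V)u^2$ is negative definite on $\mathcal K$. Then, for small $t>0$, the form $Q_{V+t(U-V)}$ is nonnegative on the sum of $\mathcal K$ and the positive spectral subspace of $\Delta-V$. Hence $N(V+t(U-V))\leqslant k$, and maximality gives $\int(U-V)\leqslant0$.

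Thus the convex set of pairs $(\int(U-V),q_U)$ with $|U|\leqslant R$ does not meet the open convex cone of pairs $(t,q)$ with $t>0$ and $q$ negative definite. Separating the two sets, we find a number $\alpha\geqslant0$ and a function $\rho=\sum u_i^2$ with $u_i\in\mathcal K$, not both zero, such that
$$
\int(U-V)(\alpha-\rho)\leqslant0\qquad\text{whenever }|U|\leqslant R .
$$
It follows that $V=R$ almost everywhere on $\{\rho<\alpha\}$, and $V=-R$ almost everywhere on $\{\rho>\alpha\}$.

We have $\frac12\Delta\rho=V\rho-\sum|du_i|^2$. So $\rho$ is strictly subharmonic on the open set $\{\rho>\alpha\}$. If this set were nonempty, it would contain a maximum point of $\rho$, which is impossible. Hence $\rho\leqslant\alpha$, and therefore $\alpha>0$. Finally, $\Delta\rho=0$ almost everywhere on $\{\rho=\alpha\}$, so that $V=\alpha^{-1}\sum|du_i|^2\geqslant0$ there.
\end{proof}

\end{document}
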